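\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wh}{\widehat}

\title[Commensurability of GBS groups of arbitrary rank]{Commensurability of generalised Baumslag--Solitar groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify generalised Baumslag--Solitar groups of arbitrary rank up to commensurability, by means of a system of linear equations. The criterion is decidable when the modular groups are virtually cyclic. In every rank $n\ge2$ commensurability is undecidable in general, even when one of the two groups is fixed.
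\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{generalised Baumslag--Solitar groups of rank $n$}, the fundamental groups of finite graphs of groups whose vertex and edge groups are all isomorphic to $\Z^n$. We call them GBS groups, whatever the rank. The Baumslag--Solitar groups $BS(p,q)$ are the case of rank one and a single loop. Higher rank brings in the groups $\Z^n\rtimes F$ with $F$ free, and the non-biautomatic CAT(0) groups of Leary and Minasyan \cite{LM}. A GBS group acts by conjugation on the rational span $V\cong\Q^n$ of a vertex group. The image of this action, the \emph{modular group}, can be any finitely generated subgroup of $\GL_n(\Q)$. Throughout, we exclude the elementary case of virtually polycyclic groups.

Groups are \emph{commensurable} if some finite index subgroup of one is isomorphic to a finite index subgroup of the other. Farb and Mosher \cite{FM} determined when solvable Baumslag--Solitar groups are commensurable, and Whyte \cite{W} treated coprime parameters. Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ} completed the classification of the groups $BS(p,q)$.

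Several results go further in rank one. Levitt \cite{Lev} solved the commensurability problem for strongly slide-free graphs without proper plateaus. Forester \cite{F2} introduced an invariant called the depth profile, Verma extended the invariant of \cite{CKZ} to a larger family (see the account in \cite{Tao}), and Tao \cite{Tao} classified a family of groups with one vertex and two loops. In higher rank there are results on isomorphism for a single loop \cite{Va}, on separability \cite{LGS} and on curvature \cite{SV}. We know of no earlier commensurability criterion for arbitrary graphs in higher rank.

\bigskip

We give such a criterion, with no restriction on the rank, the graph or the modular group. Every GBS group has a finite index subgroup that is \emph{clean}, in the sense of Section~\ref{s:fi}. To a clean group we attach a sum $W$ of subspaces $W_p\le V\otimes\Q_p$, and a graph $X$ whose cells are labelled by compact open subgroups of $W$. The label of a cell is the part of its completed stabiliser that dies in all finite quotients. The cells whose labels contain a given subgroup form a subgraph, and each component of this subgraph has an integer weight. A \emph{coupling} of two such graphs is a non-negative solution of certain homogeneous linear equations indexed by these components, see Definition~\ref{d:coupling}.

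\begin{theorem}\label{t:main}
Let $G_1$ and $G_2$ be GBS groups of any ranks, and let $(V_i,W_i,X_i)$ be the data of any clean finite index subgroup of $G_i$. Then $G_1$ and $G_2$ are commensurable if and only if the following conditions hold:
\begin{enumerate}
\item some linear isomorphism $V_1\to V_2$ takes $W_1$ to $W_2$;
\item after identification by one (equivalently, any) such isomorphism, $X_1$ and $X_2$ admit a coupling.
\end{enumerate}
\end{theorem}

Example~\ref{e:bs} shows how the cases of \cite[Theorem 1.2]{CKZ} appear in these terms. The modular group of $BS(p,q)$ is cyclic, and this property alone makes the criterion effective.

\begin{theorem}\label{t:dec}
There is an algorithm that decides whether two GBS groups, given by graphs of groups of any ranks, are commensurable, provided that each modular group is either virtually cyclic, or virtually abelian and bounded in $\GL_n(\mathbb R)$.
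\end{theorem}

The second alternative covers all groups of rank two with bounded modular group, among them the CAT(0) examples of rank two in \cite{LM}. The boundedness hypothesis cannot be dropped, and no criterion in the generality of Theorem~\ref{t:main} can be effective.

\begin{theorem}\label{t:undec}
For every $n\ge2$ there are a GBS group $G_*$ and a computable sequence of GBS groups $G_k$, all of rank $n$ and with modular groups in one diagonal subgroup $\Z^3\le\GL_n(\Q)$, such that the set of $k$ for which $G_k$ is commensurable with $G_*$ is not recursive.
\end{theorem}

Undecidability was previously known for other classes of finitely presented groups, see \cite{ALM}. We do not settle decidability for general modular groups isomorphic to $\Z^2$, or for general bounded ones.

The main work is to pass from a coupling to a commensuration. This is a statement in the spirit of Leighton's theorem \cite{Lei}, in which isomorphism of covers is replaced by deformation in the sense of \cite{F1,GL}. In Section~\ref{s:covers} we construct covers whose weighted components correspond, and in Section~\ref{s:cancel} we show that such covers are commensurable. We use Bowen's method for producing periodic configurations on free groups \cite{Bo}, and Stallings' folds \cite{St}. Our weights generalise the vector of loop counts in \cite[Section 5]{CKZ}. They, and the blocks of Section~\ref{s:covers}, are also related to the rank one isomorphism invariants and quasi-conjugacy classes of Ascari, Casals-Ruiz and Kazachkov \cite{ACK}.

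\section{Preliminaries}

We use Bass--Serre theory freely. A \emph{cell} of a graph is a vertex or an unoriented edge. A \emph{cycle} is an immersed circle, and a \emph{circuit} is an embedded one.

Fix a group $\Lambda$ acting on a partially ordered set $P$. We assume given a strictly increasing \emph{height} function $h\colon P\to\Z$ with $h(\lambda K)=h(K)+\chi(\lambda)$ for a homomorphism $\chi\colon\Lambda\to\Z$. We also assume that only finitely many elements of a given height lie below a given element. Put $\Lambda(k)=\chi^{-1}(k\Z)$. This subgroup contains the stabiliser of every element of $P$.

A \emph{filtered graph} is a graph $X$ on whose cells $\Lambda$ acts freely with finitely many orbits, with an equivariant labelling $\ell$ of the cells by $P$, such that $\ell(e)\le\ell(v)$ whenever $v$ is an endpoint of $e$. The height of a cell is the height of its label.

Each $K\in P$ gives two \emph{levels}: the level $K$ admits the labels $\ge K$, and the level $K^+$ admits the labels $>K$. A \emph{piece} is a level together with a component of the subgraph of cells that it admits. Pieces at levels $K$ are called \emph{classes}, and pieces at levels $K^+$ are called \emph{nodes}. For pieces, $c'\subset c$ means that the subgraphs are nested and that every label admitted by the level of $c'$ is admitted by that of $c$. We write $[x]$ for the class at level $\ell(x)$ containing the cell $x$.

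Let $c$ be a class at level $K$. Its \emph{own cells} are its cells labelled $K$, and its nodes are the nodes at level $K^+$ in it. Collapsing each of its nodes to a vertex gives a graph $\Gamma(c)$. The own cells form finitely many orbits under the stabiliser $\Lambda_c$. For $A$ of finite index in $\Lambda_c$ put
\[
w_A(c)=\#\{A\text{-orbits of own edges}\}-\#\{A\text{-orbits of own vertices}\}.
\]
The \emph{weight} of $c$ is $w(c)=w_{\Lambda_c}(c)$. Note that $w_A(c)=[\Lambda_c:A]\,w(c)$.

A \emph{marking} of $Y$ in $X$ is an equivariant map $\varphi$ from pieces of $Y$ to pieces of $X$ that preserves levels and inclusions. Write $\varphi(y)=\varphi([y])$ for a cell $y$. To define a marking it suffices to choose the marks of the vertices equivariantly, so that the marks of the endpoints of each edge $e$ lie in one class at level $\ell(e)$. A \emph{matching} is a weight-preserving bijective marking whose inverse is a marking.

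Two filtered graphs are \emph{equivalent} if they are equivariantly homotopy equivalent, by maps and homotopies that respect the subgraphs admitted at all levels. One example is an equivariant \emph{slide} of an endpoint of an edge $e$ along a path that has labels $\ge\ell(e)$ and avoids the orbit of $e$. Another is attaching or removing an orbit of \emph{leaves}, that is, vertices of valence one carrying the label of their edge. An equivalence induces a matching, because $-w(c)$ is the Euler characteristic of $c/\Lambda_c$ relative to the image of the nodes.

A \emph{cover} is an equivariant label-preserving covering map of constant finite degree. It need not be connected. Filtered graphs are \emph{commensurable} if they have equivalent covers. This relation is transitive, since covers pull back along covers and equivalences. Graphs that are commensurable over a finite index subgroup $\Lambda'$ are commensurable over $\Lambda$: replace a cover $Y$ by the induced cover $\Lambda\times_{\Lambda'}Y$.

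\begin{defn}\label{d:coupling}
A \emph{coupling} of $X_1$ and $X_2$ consists of two $\Lambda$-invariant functions $a_1,a_2$ with non-negative integer values and the same support, defined on the pairs $(c_1,c_2)$ of pieces of $X_1$ and $X_2$ at a common level. The members of a pair in the support are called \emph{partners}. We require the following.
\begin{enumerate}
\item[(C1)] The sum $\sum_{c_2}a_1(c_1,c_2)$ is a positive integer independent of $c_1$. If $c_1'\subset c_1$, then
\[
a_1(c_1,c_2)=\sum_{c_2'\subset c_2}a_1(c_1',c_2'),
\]
where $c_2'$ runs over pieces at the level of $c_1'$. The same holds with the indices $1$ and $2$ exchanged.
\item[(C2)] If one of two partners is a tree, then so is the other, and $a_1=a_2$ on this pair.
\item[(C3)] If $r=(c_1,c_2)$ is a pair of partner classes, with stabiliser $A=\Lambda_r$, then $a_1(r)\,w_A(c_1)=a_2(r)\,w_A(c_2)$.
\end{enumerate}
\end{defn}

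By (C1) each piece has finitely many partners, so $\Lambda_r$ has finite index in $\Lambda_{c_1}$ and in $\Lambda_{c_2}$. Also, if $c'\subset c$, then each partner of $c'$ lies in a partner of $c$, and each partner of $c$ contains a partner of $c'$.

\begin{lemma}\label{l:easy}
Commensurable filtered graphs admit a coupling. If two filtered graphs admit a coupling, then so do any covers of them.
\end{lemma}

\begin{proof}
Let $Y_i\to X_i$ be equivalent covers, and identify their pieces. Let $a_i(c_1,c_2)$ be the sum of the degrees over $c_i$ of the pieces lying over both $c_1$ and $c_2$. Then (C1) counts sheets. Condition (C2) holds because a connected finite cover of a graph is a tree exactly when the graph is, and then it has degree one. Condition (C3) holds because, for a subgroup $A$ of finite index in $\Lambda_r$ fixing all classes over $r$, the number $w_A$ is multiplied by the degree.

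For the second claim, let $\kappa$ be a piece of a cover of $X_1$, of degree $\delta$ over $c_1$. Put $a_1'(\kappa,c_2)=a_1(c_1,c_2)$ and $a_2'(\kappa,c_2)=\delta\,a_2(c_1,c_2)$. The same observations show that this is a coupling. Now repeat on the other side.
\end{proof}

Sections \ref{s:structure}--\ref{s:cancel} are devoted to the converse.

\begin{theorem}\label{t:graphs}
Suppose that the components of the filtered graphs $X_1$ and $X_2$ have torsion-free stabilisers. Then $X_1$ and $X_2$ are commensurable if and only if they admit a coupling.
\end{theorem}

\section{Finite index subgroups of GBS groups}\label{s:fi}

Let $G$ be a GBS group with Bass--Serre tree $T$. The stabilisers of cells are commensurable, so we may view them as lattices $L_x$ in one rational vector space $V$. Conjugation defines $\Delta\colon G\to\GL(V)$, whose image is the modular group $M$. The subgroup $G_{\rm ell}$ generated by the elliptic elements acts trivially on $V$. Thus the lattices descend to the tree $\bar T=T/G_{\rm ell}$, on which $F=G/G_{\rm ell}$ acts freely, and
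\begin{equation}\label{eq:split}
G\cong(\text{tree product of the }L_x\text{ over }\bar T)\rtimes F.
\end{equation}

A \emph{system} is an equivariant family of finite index subgroups $H_x\le L_x$ with $H_e=H_v\cap L_e$ whenever $v$ is an endpoint of $e$. A normal subgroup of finite index in $G$ cuts out a system. Every system arises in this way, since the graph of finite groups $L_x/H_x$ has virtually free fundamental group.

We call $G$, with its splitting, \emph{clean} if $M$ is torsion-free and every system satisfies $H_v+L_e=L_v$ for all incident $v,e$. The second condition is the analogue of the absence of proper plateaus in \cite{Lev}.

\begin{lemma}\label{l:clean}
Every GBS group has a clean subgroup of finite index. If $G$ is clean and $H\le G$ has finite index, then $H$ is clean and $T/H\to T/G$ is a covering of graphs.
\end{lemma}

\begin{proof}
By Selberg's lemma we may assume that $M$ is torsion-free. Choose a normal subgroup $H$ of finite index minimising the sum of the indices $[H_v:H_e]$ over the $G$-orbits of incident pairs. Any finite index subgroup of $H$ contains a subgroup $H'$ that is normal of finite index in $G$. We have $[H'_v:H'_e]\le[H_v:H_e]$, with equality exactly when $H'_v+H_e=H_v$. So $H$ is clean. If $G$ is clean, then $H_v/H_e\to L_v/L_e$ is bijective for every finite index subgroup $H$, which gives the second assertion.
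\end{proof}

Let $G$ be clean. Hats denote closures of lattices in $\wh V=V\otimes\wh\Z$. Let $K_x$ be the intersection of the groups $\wh H_x$ over all systems. It does not change when $G$ is replaced by a finite index subgroup. We have $K_e=K_v\cap\wh L_e$ and, by compactness, $K_v+\wh L_e=\wh L_v$. Hence the $p$-parts of all the $K_x$ span the same subspace $W_p\le V\otimes\Q_p$.

\begin{lemma}\label{l:W}
The space $W_p$ is the smallest $M$-invariant subspace of $V\otimes\Q_p$ such that $M$ preserves a $\Z_p$-lattice in the quotient. It is zero unless $p$ divides some index $[L_v:L_e]$.
\end{lemma}

\begin{proof}
All the $L_x\otimes\Z_p$ have the same image modulo $W_p$, and this image is an invariant lattice. Conversely, let $\Omega$ be an invariant lattice modulo an invariant subspace $W'$. For each $k$, the preimages of $p^k\Omega$ in the $L_x$ form a system. So $W_p\subset W'$. If $p$ divides no index, we can take $W'=0$.
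\end{proof}

Put $W=\bigoplus_pW_p$. Let $P$ be the set of compact open subgroups of $W$, and let $\Lambda$ be the stabiliser of $W$ in $\GL(V)$. Define $h$, up to a constant, by letting $h(K')-h(K)$ be the number of prime factors of $[K':K]$, with multiplicity, when $K\le K'$. The filtered graph of $G$ is
\[
X=\Lambda\times_F\bar T,\qquad \ell(\lambda,x)=\lambda K_x.
\]
Its quotient by $\Lambda$ is $T/G$, and the stabilisers of its components are the conjugates of $M$.

\begin{prop}\label{p:reduction}
Clean groups $G_1$ and $G_2$ are commensurable if and only if the pairs $(V_i,W_i)$ can be identified so that $X_1$ and $X_2$ are commensurable.
\end{prop}

Two identifications differ by an element of $\Lambda$, so they give isomorphic filtered graphs.

\begin{proof}
Let $H$ be a common finite index subgroup. A vertex stabiliser for its action on $T_1$ is finitely generated, abelian and commensurated by $H$. If it were not elliptic in $T_2$, its axis would be $H$-invariant and $H$ would be virtually polycyclic. So $H$ has the same elliptic subgroups in both trees. This identifies $V_1$ with $V_2$. It also gives equivariant maps between the trees in both directions, whose composites are homotopic to the identity along geodesics. The maps and homotopies do not decrease stabilisers, so they do not decrease the groups $K_x$. In particular $W_1=W_2$. Dividing by $H_{\rm ell}$ and inducing to $\Lambda$, we obtain an equivalence between the two filtered graphs of $H$. These cover $X_1$ and $X_2$ by Lemma~\ref{l:clean}.

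Conversely, suppose that $X_1$ and $X_2$ have equivalent covers. We may assume that their quotients by $\Lambda$ are connected. They then belong to finite index subgroups of the $F_i$, and we replace $G_i$ by the preimages of these. Change the identification by an element of $\Lambda$ so that the base components correspond, and lift to universal covers. We get an identification $F_1=F_2=F$ compatible with $\Delta$, and equivariant maps $f\colon\bar T_1\to\bar T_2$ and $g\colon\bar T_2\to\bar T_1$ taking vertices to vertices. For a vertex $v$ of $\bar T_1$, the label of $f(v)$ and the labels along $[v,gf(v)]$ contain $K_v$. For an edge $e=vv'$, the labels along $[f(v),f(v')]$ contain $K_e$. The same holds on the other side. These conditions are finitely many orbits of inclusions $K_x\subset K_y$.

Let $\Omega=\wh L_{x_0}$ for a cell $x_0$ of $\bar T_1$, so that $\Omega+W$ is $F$-invariant. Given $N\ge1$, define lattices $H_x$ by
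\begin{equation}\label{eq:H}
\wh H_x=K_x+N\Omega
\end{equation}
for $x$ in a set of orbit representatives in $\bar T_1\sqcup\bar T_2$, and extend equivariantly. For $t\in F$, the groups $\Omega$ and $\Delta(t)\Omega$ agree modulo a compact subgroup of $W$. Therefore \eqref{eq:H} holds on any prescribed finite set of cells once $N$ is sufficiently divisible. We may also assume that $N\Omega\subset\wh L_x$ on this set.

For such $N$ we have $H_x\le L_x$, $H_e=H_v\cap L_e$ and $H_v+L_e=L_v$ in both trees. So the $H_x$ define a covering of graphs of groups \cite{Bass}, and hence a subgroup of index $[L_v:H_v]$ in $G_i$. Moreover, each of the inclusions $K_x\subset K_y$ above gives $H_x\subset H_y$. Thus $f$ and $g$ induce mutually inverse equivariant isomorphisms between the two tree products of the $H_x$. By \eqref{eq:split} the two subgroups are isomorphic.
\end{proof}

\begin{example}\label{e:bs}
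Let $1\le p<q$ be coprime. The group $BS(dp,dq)$ contains with finite index the group with one vertex and $d$ loops labelled $(p,q)$, see \cite[Section 3]{CKZ}, and this subgroup is clean. A component of $X$ is a line of vertices in which consecutive vertices are joined by $d$ edges.

If $p>1$, a class of positive weight consists of two vertices and the $d$ edges between them. The indices of its level in the labels of its vertices determine $p$ and $q$. Its nodes are trees, so (C1) and (C2) give $a_1=a_2$, and then (C3) determines $d$.

If $p=1$, each class is a ray with $d$-fold edges. Its weight is $d-1$ if its level is the label of its first vertex, and $0$ otherwise. For $d>1$ the levels of non-zero weight determine $q$. No piece is a tree, so any two values $d,d'>1$ are coupled by $a_1=d'-1$ and $a_2=d-1$. For $d=1$ all classes are trees of weight zero, and only the commensurability class of $\langle q\rangle$ in $\Q^*$ matters.
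\end{example}

\section{Structure of classes}\label{s:structure}

In this section and the next, $X_1$ and $X_2$ are as in Theorem~\ref{t:graphs}, with a fixed coupling. A \emph{pair} always means a pair of partners, and inclusion of pairs is coordinatewise.

\begin{remark}\label{r:leaves}
Suppose that a group acts on a connected graph, freely on the edges and on the vertices outside one orbit, and that the quotient is a finite tree. Then that orbit is a single vertex and the graph is a tree. To see this, remove the other orbits of vertices one at a time, always choosing one of valence one.
\end{remark}

A class $c$ that is not a tree is \emph{pendant} if no cycle in $c$ contains an own edge. Equivalently, $c$ is obtained from one of its nodes by attaching trees. The other nodes are then trees, called the \emph{twigs} of $c$. We direct the own edges towards the node that is not a tree. Each twig and each own vertex emits exactly one own edge. Hence $\Lambda_c$ acts freely on the twigs, and $w_A(c)$ is the number of $A$-orbits of twigs.

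\begin{lemma}\label{l:pendant}
A partner of a pendant class is pendant.
\end{lemma}

\begin{proof}
Let $r=(c_1,c_2)$ with $c_2$ pendant, and let $A=\Lambda_r$. A tree node of $c_1$ is a partner of a twig, so its stabiliser is finite, hence trivial. Let $t_i$ be the number of $A$-orbits of tree nodes of $c_i$. Summing $a_1=a_2$ over the orbits of pairs of tree nodes gives $t_1a_1(r)=t_2a_2(r)$. Since $w_A(c_2)=t_2$, condition (C3) gives $w_A(c_1)=t_1$. So the Euler characteristic of the connected graph $\Gamma(c_1)/A$ is the number of orbits of non-tree nodes of $c_1$. There is such a node, since $c_2$ has one. Hence there is one orbit of them and the quotient is a tree. Now apply Remark~\ref{r:leaves}.
\end{proof}

\begin{lemma}\label{l:zero}
Let $R$ be a connected subgraph of a filtered graph such that, for each cell $x$ of $R$, the class $[x]$ lies in $R$ and has weight zero. Then $R$ can be directed, equivariantly, so that each vertex emits exactly one edge, and this edge has the label of the vertex. If $R$ is not a tree, it has exactly one circuit, which lies in a class without nodes.
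\end{lemma}

\begin{proof}
For a class $c$ of weight zero, the Euler characteristic of $\Gamma(c)/\Lambda_c$ is the number of orbits of nodes. If there are no nodes, the quotient has one circuit. Direct it so that all out-degrees are one, and lift. Otherwise $\Gamma(c)$ is a tree with a single node by Remark~\ref{r:leaves}, and we direct the own edges towards this node. This gives the required directions on $R$. A connected graph with all out-degrees one has at most one circuit, and that circuit is directed. The labels along it are therefore constant, and its class must be of the first kind.
\end{proof}

A class $c'\subset c$ is \emph{recurrent} in the class $c$ if it contains a translate of $c$. We use the same word for pairs of classes. A cell $x$ of $c$ is recurrent if $[x]$ is, so own cells are recurrent. The cells that are not recurrent form a subgraph $c^\circ$.

\begin{lemma}\label{l:rec}
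Let $r=(c_1,c_2)$ be a pair of classes and let $c_1'$ be recurrent in $c_1$. Then $c_1'$ has exactly one partner $c_2'$ in $c_2$, and $(c_1',c_2')$ is recurrent in $r$. Likewise, in a cover of $X_1$, each class over $c_1$ contains exactly one class over $c_1'$, and this class is recurrent in it.
\end{lemma}

\begin{proof}
Let $\lambda c_1\subset c_1'\subset c_1$. Inclusion maps the partners of $\lambda c_1$ onto those of $c_1'$, and these onto the partners of $c_1$. The first and last sets have the same finite size, so both maps are bijections. Together with translation by $\lambda$ they define a permutation of the partners of $c_1$. If $k$ is its order, then $\lambda^kr\subset(c_1',c_2')$. For covers, replace partners by the classes lying over a given class.
\end{proof}

A class $c$ that is not a tree is \emph{tame} if no cycle in $c$ contains a recurrent edge. It is then obtained by attaching trees to one component of $c^\circ$, called its \emph{root}. Tame classes are pendant, and a class that is recurrent in a tame class is tame.

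We call a filtered graph $X$ \emph{wide} if every class $c$ satisfies the following.
\begin{enumerate}
\item[(W1)] If some cycle in $c$ contains a recurrent edge, then so does some circuit in $c$ that embeds in $X/\Lambda$.
\item[(W2)] If $\Lambda_c$ is infinite and some cycle in $c$ contains an own edge, then $c$ has two circuits that contain own edges and embed disjointly in $X/\Lambda$.
\end{enumerate}

\begin{lemma}\label{l:wide}
Every filtered graph has a wide cover, and covers of wide graphs are wide.
\end{lemma}

\begin{proof}
Given finitely many immersions of finite connected graphs into $X$, there is a cover $X'$ such that each of their elevations embeds in $X'/\Lambda$. This follows from M.~Hall's theorem \cite{St} for $X/\Lambda$, after passing to a regular cover. We apply it to the following immersions.

For each orbit of edges $e$ choose, if possible, a cycle through $e$ in a class in which $e$ is recurrent. Every class as in (W1) contains a translate of one of these cycles whose distinguished edge is recurrent. For each of the finitely many orbits of classes as in (W2), choose a cycle through an own edge, a disjoint translate of it in the same class, and a finite connected subgraph of the class containing both. The elevations give (W1) and (W2) for $X'$, by Lemma~\ref{l:rec}. The second assertion also follows by taking elevations.
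\end{proof}

\section{Covers with matching classes}\label{s:covers}

\begin{prop}\label{p:match}
If $X_1$ and $X_2$ are wide, then they have covers with a matching in which matched pieces lie over partners.
\end{prop}

We build the covers in stages. Let $\Sigma_0$ be the set of pairs of tree classes. Say that two other pairs of classes are in the same \emph{block} if each contains a translate of the other. Only finitely many blocks contain a pair with an own cell on either side. List them as $Q_1,\dots,Q_m$, in such a way that a pair in $Q_j$ contains no pair from a later block. Put $\Sigma_j=\Sigma_{j-1}\cup Q_j$.

A \emph{realisation} of $\Sigma=\Sigma_j$ consists of an integer $N\ge1$ and filtered graphs $Y_1,Y_2$. Each $Y_i$ has an equivariant label-preserving immersion into $X_i$ and a marking in $X_{3-i}$, so each piece of $Y_i$ \emph{lies over} a piece of $X_1$ and a piece of $X_2$. We require the following.
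\begin{enumerate}
\item[(R1)] For each cell $y$ of $Y_i$, the class $[y]$ lies over a pair in $\Sigma$. For $r=(c_1,c_2)\in\Sigma$, each own cell of $c_i$ has exactly $Na_i(r)$ lifts $y$ with $[y]$ over $r$.
\item[(R2)] There is a matching of $Y_1$ and $Y_2$ in which matched pieces lie over the same pair. We identify matched pieces.
\item[(R3)] If $r\in\Sigma$ is a pair of non-tree classes without nodes, then the two degrees of each class over $r$ are in the ratio $a_1(r):a_2(r)$.
\end{enumerate}
By (C1) and (R1), the classes of $Y_i$ over $r\in\Sigma$ together cover $c_i$ with degree $Na_i(r)$. A disjoint union of copies of a realisation is a realisation. A realisation of $\Sigma_m$ proves Proposition~\ref{p:match}.

\begin{lemma}\label{l:tree}
The set $\Sigma_0$ has a realisation.
\end{lemma}

\begin{proof}
Write $a=a_1=a_2$ on pairs of trees. Let $B_i\subset X_i$ be the subgraph of cells whose classes are trees. By a \emph{marked cover} we mean a cover $Y$ of $B_1$ with a marking $\varphi$ in $X_2$ that satisfies (R1) for some $N$. Marked covers exist: take the prescribed lifts of the cells, and attach the edges by bijections, which (C1) provides. We first find one with the following property:
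\begin{equation}\label{eq:inj}
\text{distinct nodes of a lift of a tree class have distinct marks.}
\end{equation}
There are finitely many orbits of triples $(\nu,\nu',\nu_2)$ in which $\nu\ne\nu'$ are nodes of one tree class of $X_1$ and $\nu_2$ is a partner of both. For each orbit choose a \emph{test path} from $\nu$ to $\nu'$ in that class. A lift of the path, or of a translate, is \emph{bad} if the marks of both endpoints lie in $\nu_2$, or in its corresponding translate. Property \eqref{eq:inj} says that there are no bad lifts. Choose $C$ so that the heights along a test path exceed the height of its class by at most $C$.

\emph{Step 1: one pair.} Let $r=(c_1,c_2)\in\Sigma_0$ and $A=\Lambda_r$. The matrix $a(\nu_1,\nu_2)$ on the nodes of $c_1$ and $c_2$ has all row and column sums equal to $a(r)$. Suppose that $\nu_1$ has non-trivial, hence infinite, stabiliser in $A$. A finite index subgroup of this stabiliser fixes all partners of $\nu_1$ in $c_2$. Since $A$ acts freely on the edges of the tree $\Gamma(c_2)$, there is only one such partner. By symmetry, the nodes with non-trivial stabilisers are paired bijectively. On the other nodes, the matrix defines modulo $A$ a finite regular bipartite multigraph. By K\H{o}nig's theorem, the whole matrix is therefore a sum of $A$-equivariant bijections $\sigma_1,\dots,\sigma_{a(r)}$.

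Replace $Y$ by $a(r)$ copies of itself. Colour the lifts over $r$ of the nodes and own vertices of $c_1$ by $1,\dots,a(r)$. Do this $A$-invariantly, using the colours equally often over each node or vertex, and so that a lift of $\nu_1$ of colour $s$ has mark $\sigma_s(\nu_1)$. Over free orbits this is possible by counting. Over the other nodes, colour each lift by the copy containing it. Now reattach the lifts over $r$ of the own edges so that they join equal colours.

\emph{Step 2: few bad lifts.} Fix $k>C$ and work equivariantly under $\Lambda(k)$. For $j=k,k-1,\dots,1$ in turn, apply Step 1 to all orbits of pairs with own edges and height congruent to $j$ modulo $k$. This yields a marked cover in which the test paths of these classes have no bad lifts. Indeed, the portions of such a path inside nodes use no edges of height congruent to $j$, so each lift keeps its colour. If $j\le k-C$, the later steps do not change the lifts of these paths. At the end, bad lifts occur for at most $C$ residues of the height.

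We can start this process from any residue. Induce the $k$ resulting covers to $\Lambda$, take copies to equalise their degrees, and form their union. We obtain a marked cover in which the proportion of bad lifts of each test path is at most $C/k$.

\emph{Step 3: no bad lifts.} Here we follow the method of \cite{Bo}. A marked cover amounts to a finite cover of $B_1/\Lambda$ whose vertices carry symbols from a finite set, namely the orbits of their marks. Fix a radius larger than the lengths of the test paths, and at least one. For a vertex of $B_1/\Lambda$, a \emph{pattern} is an assignment of symbols to the ball of this radius about its lift to the universal cover, satisfying the edge condition for markings.

Let $Nf(\pi)$ be the number of vertices in the cover that see the pattern $\pi$. The numbers $f(\pi)$ satisfy finitely many rational linear equations. First, the sum over the patterns with a given central symbol is the corresponding value of $a$. Second, for each edge, the patterns at its two ends induce the same distribution on the intersection of the two balls. By Step 2 and compactness, there is a non-negative solution that vanishes on all patterns showing a bad path from the centre. Hence there is a rational such solution $f$.

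Clear denominators and take $Nf(\pi)$ vertices for each pattern $\pi$. Over each edge, join these vertices by a bijection respecting the symbols on the intersection of the balls. Following geodesics, we see that each vertex of the resulting cover sees its assigned pattern. This gives a marked cover $Y_1$ satisfying \eqref{eq:inj}.

\emph{Step 4: injectivity.} Let $\kappa$ be a class of $Y_1$ over $(c_1,c_2)\in\Sigma_0$. We claim that $\varphi$ is injective on the classes contained in $\kappa$. Otherwise, choose distinct classes $\kappa',\kappa''\subset\kappa$ with the same mark and at minimal distance. Let $K'$ be their level, and let $\beta$ be the shortest path between them. Some edge of $\beta$ has a label that is not $\ge K'$. Choose such an edge with minimal label $K_0$, and let $\theta$ be its class.

The intersection $\theta\cap\beta$ is a segment, say from $x$ to $y$. Both $x$ and $y$ have labels $>K_0$. Indeed, a vertex labelled $K_0$ is not in $\kappa'\cup\kappa''$, and by minimality its adjacent edges in $\beta$ are labelled $K_0$. So $x$ and $y$ lie in distinct nodes of $\theta$. By \eqref{eq:inj}, some own edge $e$ of $\varphi(\theta)$ separates $\varphi(x)$ from $\varphi(y)$ in the tree $c_2$.

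The subgraphs $\varphi(x)$, $\varphi(y)$ and $\varphi(\kappa')=\varphi(\kappa'')$, together with the marks of the edges of $\beta$ outside $\theta$, have connected union. The first three do not contain $e$. So $e$ lies in $\varphi(z)$ for an edge $z$ of $\beta$ outside $\theta$. Then $\ell(z)\le K_0$, hence $\ell(z)=K_0$ and $\varphi(z)=\varphi(\theta)$. The distinct classes $[z]$ and $\theta$ are closer than $\kappa'$ and $\kappa''$, a contradiction.

\emph{Step 5: the second cover.} Let $c_2'\subset c_2$ be a class. By (C1) and (C2), the number of classes marked $c_2'$ inside lifts of $c_1$ is
\[
N\sum_{c_1'\subset c_1}a(c_1',c_2')=Na(c_1,c_2).
\]
This is the number of classes $\kappa$ over $(c_1,c_2)$. By Step 4, each such $\kappa$ contains exactly one class marked $c_2'$.

Let the cells of $Y_2$ be the pairs $(x,\kappa)$, where $x$ is a cell of $B_2$ and $\kappa$ is a class of $Y_1$ marked $[x]$. The endpoint of $(e,\kappa)$ over $v$ is $(v,\kappa')$, where $\kappa'$ is the class in $\kappa$ marked $[v]$. This is a cover of $B_2$, and $(x,\kappa)\mapsto\kappa$ defines a marking of $Y_2$ in $Y_1$. Conversely, for $\kappa$ over a pair in $\Sigma_0$, the cells $(x,\kappa')$ with $\kappa'\subset\kappa$ form a lift of $\varphi(\kappa)$. This defines a marking of $Y_1$ in $Y_2$. The two markings are inverse on the classes of vertices, hence everywhere. They preserve weights by (C2) and (C3). Marking $Y_2$ in $X_1$ through $Y_1$ gives the realisation.
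\end{proof}

Now suppose that $\Sigma_{j-1}$ has a realisation, and let $Q=Q_j$. For $r=(c_1,c_2)\in Q$, Lemma~\ref{l:rec} shows that the classes of $Y_i$ over $r$ form a cover of $c_i^\circ$ of degree $Na_i(r)$. To enlarge $Y_i$, we add equivariantly $Na_i(r)$ lifts over $r$ of each own cell of $c_i$, for all $r\in Q$. By (C1), each endpoint of an own edge then has $Na_i(r)$ lifts with marks in $c_{3-i}$. Attaching the new edges amounts to choosing a bijection between these two sets. Since $\Lambda$ acts freely on edges, the choices for different orbits of marked edges are independent. Every choice gives (R1).

\begin{lemma}\label{l:wild}
If no pair in $Q$ has a tame member, then $\Sigma_j$ has a realisation.
\end{lemma}

\begin{proof}
Fix $i$ and $r\in Q$. By (W1), some circuit in $c_i$ passes through a recurrent edge $e$ and through no other translate of $e$. By Lemma~\ref{l:rec}, the lifts of $e$ in the part of $Y_i$ over $r$ are governed by a single bijection. Choose all other bijections arbitrarily, and then choose this one so that the monodromy of the circuit is transitive. There is now only one class over $r$. Any $r'\in Q$ contains a translate of $r$, and by Lemma~\ref{l:rec} each class over $r'$ contains a class over that translate. So there is only one class over $r'$ as well.

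Do this on both sides. Extend the matching and its inverse by sending each new vertex over $r'$ to the unique class over $r'$ on the other side. Uniqueness gives the edge condition for the new edges, and shows that the two markings are still inverse. The class over $r'$ has degrees $Na_1(r')$ and $Na_2(r')$. This gives (R3), and equality of weights follows from (C3).
\end{proof}

\begin{lemma}\label{l:tame}
If some pair in $Q$ has a tame member, then $\Sigma_j$ has a realisation.
\end{lemma}

\begin{proof}
Say the tame member is in $X_2$. Then for every $r=(c_1,c_2)\in Q$ the class $c_2$ is tame, and both classes are pendant by Lemma~\ref{l:pendant}. In particular all their recurrent edges are directed. Until Step 4, $Y_1$ and $Y_2$ denote the graphs before enlargement.

\emph{Step 1: $c_1$ is tame.} Call the twigs of the classes recurrent in $c_i$ its \emph{$Q$-twigs}. They lie in $c_i^\circ$, since the class of a recurrent cell is not a tree. Collapse each component of $c_i^\circ$ to a vertex. In the resulting graph, a recurrent vertex has out-degree one, and the out-degree of a component is the number of $Q$-twigs in it.

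For $i=2$ this graph is a tree directed towards the root $R_2$. So $R_2$ contains no $Q$-twig, and every other component of $c_2^\circ$ is a tree containing exactly one. Thus each class of $Y_2$ over $r$ contains at most one lift of a $Q$-twig, and those containing none are the lifts of $R_2$. By Lemma~\ref{l:rec}, the lifts of $Q$-twigs on either side are the nodes lying over pairs of twigs of pairs in $Q$, so the matching preserves them. Hence each component of $c_1^\circ$ contains at most one $Q$-twig, and some component $R_1$ contains none.

A connected graph with out-degrees at most one and with a sink is a tree directed towards that sink. So every recurrent edge separates $c_1$, and $c_1$ is tame by (W1). Its root is $R_1$, since all recurrent edges point towards the root. Over $r$, the lifts of $R_1$ are matched with those of $R_2$. We call them \emph{root lifts}, and write $\delta_i(\rho)$ for the degree of a root lift $\rho$ over $R_i$.

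\emph{Step 2: the ratio $\delta_1(\rho):\delta_2(\rho)$ depends only on $r$.} Let $A$ be a finite index subgroup of $\Lambda_r$ fixing all root lifts over $r$. By our finiteness assumption on $P$, the cells of a given height $s$ in $c_i$ form finitely many $A$-orbits. If $R$ is a root or a root lift, put
\[
\mu_s(R)=\sum|w_{A\cap\Lambda_{c}}(c)|,
\]
summing over the $A$-orbits of classes $c$ of cells of height $s$ in $R$. The matching preserves $\mu_s$. We can also write $\mu_s(R)$ as the sum of $\pm\operatorname{sign}w([x])$ over the orbits of cells $x$ of height $s$, with plus for edges and minus for vertices. So $\mu_s$ is multiplied by the degree under covers, and
\[
\delta_1(\rho)\mu_s(R_1)=\delta_2(\rho)\mu_s(R_2).
\]
This proves the claim unless all the $\mu_s(R_i)$ vanish. In that case, by Lemma~\ref{l:zero}, $R_i$ has a unique circuit, lying in a class $o_i$ without nodes. Each $\rho$ contains a unique class over $o_i$, of degree $\delta_i(\rho)$. The classes over $o_1$ and $o_2$ are matched, and the claim follows from (R3) for $(o_1,o_2)$.

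\emph{Step 3: distributing the twigs.} By Step 2 we have $\delta_i(\rho)=t(\rho)a_i(r)$ for rational numbers $t(\rho)$ with sum $N$. Let $a$ be the matrix $a_1=a_2$ on the twigs of $c_1$ and $c_2$. The matrix $t(\rho)a$ has row sums $\delta_1(\rho)$ and column sums $\delta_2(\rho)$. Since $\Lambda_r$ acts freely on twigs, we can view it as a weighting of the edges of a finite bipartite multigraph. By integrality of transportation polytopes, it is a rational convex combination of $\Lambda_r$-invariant non-negative integer matrices with the same row and column sums.

Replace the realisation by sufficiently many copies, increasing $N$ accordingly. We can then assign one of these integer matrices $b_\rho$ to each root lift, constant on $\Lambda_r$-orbits, so that $\sum_\rho b_\rho=Na$. There are $Na(\tau_1,\tau_2)$ nodes over a pair of twigs $(\tau_1,\tau_2)$. Choose an equivariant map $\pi$ that sends $b_\rho(\tau_1,\tau_2)$ of them to $\rho$. Then, for $i=1,2$, each twig of $c_i$ has exactly $\delta_i(\rho)$ lifts sent to $\rho$. Do this for each of the finitely many orbits of pairs in $Q$ that have twigs.

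\emph{Step 4: attaching the edges.} Let $e$ be an own edge of $c_i$. Its \emph{depth} is the number of recurrent edges on the shortest path from its head to $R_i$. These edges have smaller depth than $e$. Indeed, the path follows the directions, and the root of a recurrent class lies in $R_i$.

We attach the lifts in order of increasing depth. When we reach $e$, the path above can already be lifted, and it leads exactly $\delta_i(\rho)$ lifts of the head of $e$ to each $\rho$. If $e$ leaves a twig, Step 3 lets us choose its bijection so that each lift $\tau$ of the twig is led to $\pi(\tau)$. If $e$ leaves an own vertex, choose any bijection.

In the enlarged graph, slide the heads of the new edges into the root lifts, in order of decreasing depth. The new vertices become leaves, and we remove them. So the enlarged graph is equivalent to the old graph with one edge added from each $\tau$ to $\pi(\tau)$, labelled by the level of $\pi(\tau)$. This description is the same on both sides. Hence the matching extends and preserves weights. Condition (R3) has no new instances.
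\end{proof}

Lemmas \ref{l:tree}, \ref{l:wild} and \ref{l:tame} prove Proposition~\ref{p:match}.

\section{Commensurability of graphs with matching classes}\label{s:cancel}

\begin{prop}\label{p:cancel}
Let $Y_1$ and $Y_2$ be wide filtered graphs whose components have torsion-free stabilisers. Suppose that they have a matching under which tree classes correspond to tree classes, and pendant classes to pendant classes. Then they are commensurable.
\end{prop}

We would like to exchange the own edges one class at a time. The difficulty is that the necessary slides may run over higher translates of the edges being moved. We avoid this by separating the heights modulo a large integer.

\begin{proof}
\emph{Step 1: common vertices.} For each vertex $v$ of $Y_2$, attach to $Y_1$ a leaf labelled $\ell(v)$ at a vertex of the class matched with $[v]$. Do this equivariantly, and also with the two graphs exchanged. The graphs now have the same vertices, and matched pieces have the same vertex sets. For a class $c$ with stabiliser $A$, the two collapsed graphs $\Gamma_1=\Gamma_1(c)$ and $\Gamma_2=\Gamma_2(c)$ have the same vertices and the same number of $A$-orbits of edges.

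\emph{Step 2: one class.} A \emph{move} on an $A$-graph is a slide of one orbit of edges along another, or the attachment or removal of a free orbit of auxiliary leaves. We claim that one of the following holds.
\begin{enumerate}
\item[(a)] Finitely many moves change $\Gamma_1$ into $\Gamma_2$.
\item[(b)] For $i=1,2$, slides change $\Gamma_i$ into a connected graph $\Gamma_i'$ with two further orbits of loops, based at the orbit of a chosen vertex $z$.
\end{enumerate}

Suppose first that $c$ is a tree or is pendant, so that both $\Gamma_i$ are trees. Map $\Gamma_1$ to $\Gamma_2$ by the identity on vertices and by geodesics on edges. Subdivide $\Gamma_1$ by auxiliary vertices to make the map simplicial. Subdivision is a composite of moves. Suppose that two edges $e,e'$ with a common origin have the same image. They lie in different orbits, since $A$ acts freely on the edges of $\Gamma_2$. Their other endpoints $x,x'$ have the same image $y$, so one of them, say $x'$, is auxiliary.

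These endpoints also lie in different orbits. For if $x'=gx$, then $g$ fixes the original vertex $y$. It therefore fixes the midpoint of $[x,gx]$, and takes $e$ to $e'$. So we can fold $e$ and $e'$ by moves: slide $e$ along $e'$, then slide all other edge ends at $x'$ along $e$, and remove the leaf $x'$. Each fold reduces the number of orbits of edges. The process ends with an isomorphism onto $\Gamma_2$, which gives (a).

If $A$ is trivial, the $\Gamma_i$ are finite connected graphs with the same vertices and equally many edges. Both can be slid to the same star with loops at its centre, so (a) holds. In the remaining case $A$ is infinite and (W2) applies on both sides. It gives two orbits of edges whose removal leaves $\Gamma_i$ connected. Sliding them into loops gives (b).

In case (b), let $s$ be the number of orbits of edges in each $\Gamma_i'$. Slides change $\Gamma_1'$ with $s$ orbits of loops at $z$ into $\Gamma_1'\cup\Gamma_2'$, and change this into $\Gamma_2'$ with $s$ orbits of loops at $z$. We call this sequence the \emph{conversion}.

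\emph{Step 3: exchanging own edges.} All these moves can be performed on the actual own edges of $c$, if we also slide their endpoints along paths inside the nodes of $c$ in $Y_1$. Such slides also put the endpoints in their exact positions in $Y_2$, or at an actual vertex $z$ for the loops. Only finitely many orbits of these \emph{auxiliary paths} are needed.

Let $Z$ be a filtered graph over $\Lambda(k)$, on the same vertices, containing the own edges of $c$ in $Y_1$. Suppose that the endpoints of each auxiliary path are joined in $Z$ by a path that is admitted at the level of $c$ and avoids the $\Lambda(k)$-translates of those edges. We claim that replacing these translates by the translates of the own edges of $c$ in $Y_2$ gives a graph commensurable with $Z$.

In case (a) the two graphs are equivalent. In case (b), first create the two orbits of loops in each graph. If $s=0$ we are done. Otherwise take the $s$-fold cyclic covers dual to the first orbit of loops. Each consists of $s$ copies of the rest of the graph, joined cyclically at the copies of $z$. Slide the $s$ remaining orbits of loops into the first copy and perform the conversion there. Then slide them into the second copy, and continue. After $s$ conversions, one cover has become the other. This proves the claim.

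\emph{Step 4: all classes.} There are finitely many orbits of classes with own cells. So we can choose $C$ with two properties. The auxiliary paths of a class of height $t$ have heights at most $t+C$. The endpoints of each edge $e$ of $Y_1$ are joined in $Y_2$ by a path with labels $\ge\ell(e)$ and heights at most $h(\ell(e))+C$.

Let $k=2C+1$. For $0\le t\le k$, let $Z_t$ have the edges of $Y_2$ whose heights are congruent modulo $k$ to one of $0,\dots,t-1$, and the edges of $Y_1$ of all other heights. These are filtered graphs over $\Lambda(k)$, with $Z_0=Y_1$ and $Z_k=Y_2$.

Consider a class of height $t$, where $0\le t<k$. The argument for heights congruent to $t$ is the same. An edge of one of its auxiliary paths has height in $(t,t+C]$. If this height is less than $k$, the edge belongs to $Z_t$. Otherwise we replace the edge by a path in $Y_2$ with heights in $[k,t+2C]\subset[k,k+t)$, and this path belongs to $Z_t$. In neither case do we use an edge of height congruent to $t$. We can therefore apply Step 3 to the $\Lambda(k)$-orbits of these classes one after another. It follows that $Z_t$ and $Z_{t+1}$ are commensurable. Thus $Y_1$ and $Y_2$ are commensurable over $\Lambda(k)$, and hence over $\Lambda$.
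\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{t:graphs} and \ref{t:main}]
Commensurable graphs admit a coupling by Lemma~\ref{l:easy}. Conversely, given a coupling, we may assume by Lemmas \ref{l:easy} and \ref{l:wide} that both graphs are wide. Proposition~\ref{p:match} gives matched covers, and these are wide. A class in a cover is a tree, or is pendant, exactly when its image is. By (C2) and Lemma~\ref{l:pendant}, Proposition~\ref{p:cancel} applies. This proves Theorem~\ref{t:graphs}, and Theorem~\ref{t:main} follows from Proposition~\ref{p:reduction}.
\end{proof}

For Theorem~\ref{t:dec} we use two known algorithms. The first-order theory of the valued field $\Q_p$ is decidable, by work of Ax, Kochen and Ershov, see \cite{AK}. The multiplicative relations among finitely many units of a finite-dimensional commutative $\Q$-algebra can be computed \cite{LS}.

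\begin{proof}[Proof of Theorem \ref{t:dec}]
Commensurable pairs of finitely presented groups can be enumerated. So it suffices to recognise the pairs that are not commensurable.

\emph{Step 1: labels.} The $p$-part of a system is described by finitely many matrices over $\Z_p$, and only primes dividing an edge index matter. Hence the condition on systems in the definition of cleanness is decidable, and the groups $K_x$ are first-order definable. Every element of $P$ has the form $W\cap\wh L$ for a rational lattice $L$. We can thus name labels, act on them by matrices, and compare them effectively.

\emph{Step 2: modular groups.} Fix an odd prime $q$ dividing no edge index. Pass to the subgroups whose modular matrices are congruent to $1$ modulo $q$, and then, by enumeration, to clean subgroups. The $q$-adic logarithm shows that roots are unique among conjugates of such matrices, and that each such matrix is a polynomial in any of its non-zero powers. So the $M_i$ are free abelian. Their finite index subgroups span the same algebras and have the same centralisers as the $M_i$. We may assume that $\dim V_1=\dim V_2$ and that the $M_i$ have equal ranks.

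A commensuration conjugates a finite index subgroup of $M_1$ to one of $M_2$. We list the possible isomorphisms, up to restriction to finite index. If the $M_i$ are bounded, they span products of number fields. There are finitely many isomorphisms between these algebras, and we retain those that make the $M_i$ commensurable. If $M_i=\langle m_i\rangle$, the isomorphism has the form $m_1^k\mapsto m_2^l$. Comparing eigenvalues leaves finitely many computable ratios $k/l$, unless both $m_i$ are unipotent. In that case $W_i=0$, and we shall see that only the existence of a conjugation matters. It then suffices to try $k=l=1$, since a unipotent matrix is conjugate to all its non-zero powers.

Linear algebra decides whether each listed isomorphism is induced by a conjugation. If it is, pass to finite index subgroups and conjugate, so that $M_1=M_2=M$. Then $W_1=W_2=W$ by Lemma~\ref{l:W}. Let $X_i^0=M\times_{F_i}\bar T_i$, a connected filtered graph over $M$. By Theorem~\ref{t:graphs} and the proof of Proposition~\ref{p:reduction}, the question is whether $X_1^0$ and $gX_2^0$ admit a coupling over $M$, for some $g\in\GL(V)$ centralising $M$. Here $g$ acts on the labels.

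If $W=0$, then $G_i\cong\Z^n\rtimes F_i$ with $F_i$ non-abelian. Each $X_i^0$ is a single non-tree class of positive weight, so a coupling exists. Assume from now on that $W\ne0$.

\emph{Step 3: pieces.} By Lemma~\ref{l:W}, the eigencharacters of $M$ on $W_p$ are those with non-trivial $p$-adic valuation. No element $m\ne1$ of $M$ has all these valuations zero. This is clear if $M$ is cyclic, and follows from Kronecker's theorem if $M$ is bounded. So $M$ acts freely on $P$.

Fix $K\in P$, a cell $x$ and an integer $N$ with $NK_x\subset K$. If $mK_x\supset K$, then the eigenvalues of $Nm^{-1}$ on $W$ are integral. If $M$ is bounded, its eigencharacters are closed under inversion, so this confines $m$ to a computable finite set. The same holds if $M$ is cyclic and its generator has valuations of both signs.

Otherwise $M=\langle m\rangle$, where $m^{-1}$ contracts $W$. At a given level, the exponents $j$ for which $m^jx$ is admitted are bounded below and include all large integers. Both bounds are computable, using a power $m^s$ with $m^sK_x\supset K_x$. Take a finite connected subgraph $D$ that meets $mD$ and whose translates cover $X_i^0$. For large $j$ the subgraphs $m^jD$ lie in a single piece, and only finitely many other cells are admitted. That piece is a tree exactly when $X_i^0$ is, that is, when $F_i\cong\Z$.

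In all cases there are finitely many pieces at each level. We can compute them, their inclusions and their weights, and decide which are trees.

\emph{Step 4: finitely many choices of $g$.} Suppose that all weights in $X_i^0$ vanish. By Lemma~\ref{l:zero}, $X_i^0$ is a tree directed towards an end, along which the labels increase and exhaust $W$. There is then exactly one piece at each level. If this happens on both sides, $a_1=a_2=1$ is a coupling. If it happens on just one side, there is no coupling.

Otherwise, by (C3), $g$ must take the label of some cell $y$ of $X_2^0$ to that of some cell $x$ of $X_1^0$. Multiplying $g$ by an element of $M$, we may take $x$ and $y$ from fixed finite sets of orbit representatives. For a computable $N$, all labels of representatives in $X_2^0$ lie between $NK_y$ and $N^{-1}K_y$. Their images lie between $NK_x$ and $N^{-1}K_x$, which leaves finitely many possible labellings of $gX_2^0$.

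Each possibility is an open first-order condition on $g$ at finitely many primes. The rational units of the centraliser algebra of $M$ are dense in the product of its unit groups at these primes. So we can decide which possibilities occur.

\emph{Step 5: the equations.} We are left with finitely many pairs of filtered graphs. For each, (C1) expresses a coupling linearly in the finitely many unknowns $a_1([v_1],c_2)$ and $a_2(c_1,[v_2])$, where $v_i$ runs over orbit representatives of vertices. Fix which unknowns are positive. Each requirement in Definition~\ref{d:coupling} is then a computable homogeneous linear equation or a computable condition on this support. A descending chain of subspaces stabilises. So if there is no coupling, finitely many requirements already exclude every support. Enumerating the requirements and using linear programming, we eventually detect this.
\end{proof}

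\begin{proof}[Proof of Theorem \ref{t:undec}]
We use a deterministic two-counter machine, with initial state $q_0$ and halting state $q_h$. Every state $q\ne q_h$ has one instruction. Either it increments a counter and passes to a state $q'$, or it tests a counter, passing to $q'$ if the counter is zero, and otherwise decrementing it and passing to $q''$. By Minsky's theorem \cite{Mi}, there is a machine for which halting from $(q_0,k,0)$ is undecidable. We may assume that it halts only with empty counters and that its state graph is connected.

Put
\begin{gather*}
D_m=\operatorname{diag}(1,m,1,\dots,1),\qquad U_m=\{x\in\Z^n: x_1\equiv x_2 \bmod m\},\\
E(\alpha,\beta)=D_{4^\alpha3^\beta}U_6\qquad(\alpha,\beta\ge0).
\end{gather*}
In the first two coordinates, $E=E(\alpha,\beta)$ is generated by $(1,m)$ and $(0,6m)$, where $m=4^\alpha3^\beta$. Consequently none of these lattices contains another, and
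\begin{equation}\label{eq:tests}
\begin{aligned}
E\subset U_2&\iff\alpha=0,&\qquad E\subset D_4\Z^n&\iff\alpha>0,\\
E\subset U_3&\iff\beta=0,& E\subset D_3\Z^n&\iff\beta>0.
\end{aligned}
\end{equation}

Take a vertex with group $\Z^n$ for each state. For an increment of the first counter, add an edge identifying $\Z^n$ at $q$ with $D_4\Z^n$ at $q'$ by $D_4$. For a test, add an edge identifying the copies of $U_2$ at $q$ and $q'$ by the identity, and an edge identifying $\Z^n$ at $q''$ with $D_4\Z^n$ at $q$ by $D_4$. Treat the second counter in the same way, with $D_3$ and $U_3$. Represent the configuration $(q,\alpha,\beta)$ by the subgroup $E(\alpha,\beta)$ at $q$. By \eqref{eq:tests}, carrying this subgroup across an edge whose group contains it is exactly a forward or backward step of the machine.

Given a configuration $(q,\alpha,\beta)$, enlarge the graph of groups as follows. Join a vertex $u$ with group $\frac15E(\alpha,\beta)$ to $q$ along $E(\alpha,\beta)$. Join a vertex $u'$ with group $\frac17E(0,0)$ to $q_h$ along $E(0,0)$. Finally, at every vertex, with group $L$ say, add a loop identifying $6L$ with $35L$ by the scalar $35/6$. Let $G_k$ be the group obtained from $(q_0,k,0)$, and $G_*$ the group obtained from $(q_h,0,0)$. The modular groups lie in $\langle D_4,D_3,35/6\rangle\cong\Z^3$.

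For any system, the finite group $A=L_v/H_v$ satisfies $6A\cong35A$, so its order is prime to $210$. All edge indices divide a power of $210$. Hence these groups are clean, and $K_x=\prod_{p\mid210}L_x\otimes\Z_p$.

If the machine halts from $(q_0,k,0)$, we can slide the edge from $u$ along the computation. Since scalars commute with all matrices, this gives $G_k\cong G_*$.

For the converse, consider the following property of a filtered graph.
\begin{enumerate}
\item[$(*)$] Some class $c$, at a level $K$, contains a class $c'$ without nodes at level $\frac15K$, and also contains a class at level $\frac17K$.
\end{enumerate}
By (C1), this property passes from one of two coupled graphs to the other. It holds for $G_*$: take the class of a lift of the edge joining $u$ to $q_h$. So if $G_k$ is commensurable with $G_*$, it satisfies $(*)$ by Theorem~\ref{t:main}.

All cells of $c'$ are labelled $\frac15K$, so $c$ is strictly larger than $c'$ as a graph. An edge of $c$ that meets $c'$ but is not in it has index a non-trivial power of $5$ in the adjacent vertex group. Only the edge joining $u$ to $q_0$ has this property, and only at $u$. Therefore $c$ is the class of a lift of that edge.

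Now follow paths in $c$. At each vertex over a state, $K$ corresponds to a lattice $E(\alpha,\beta)$, for a configuration linked to $(q_0,k,0)$ by forward and backward steps. No scalar loop is admitted, since $E(\alpha,\beta)$ contains a primitive vector, and $K$ corresponds to $5L_u$ at $u$ and to $7L_{u'}$ at $u'$. The edges to $u$ and $u'$ are admitted only at their respective configurations. A vertex of $c$ whose label contains $\frac17K$ must lie over $u'$. So $(q_h,0,0)$ is linked to $(q_0,k,0)$. One step of a deterministic machine does not affect whether it halts, so the machine halts from $(q_0,k,0)$.

Thus $G_k$ is commensurable with $G_*$ exactly when the machine halts on input $k$.
\end{proof}

\end{document}
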